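\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Field}{\mathbb F_2}
\newcommand{\kk}{\Bbbk}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\HFa}{\widehat{\mathit{HF}}}
\newcommand{\CFa}{\widehat{\mathit{CF}}}
\newcommand{\HFKa}{\widehat{\mathit{HFK}}}
\newcommand{\CFAa}{\widehat{\mathit{CFA}}}
\newcommand{\CFDDa}{\widehat{\mathit{CFDD}}}
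\newcommand{\SFH}{\mathit{SFH}}
\newcommand{\rKh}{\widetilde{\mathit{Kh}}}
\newcommand{\MCG}{\mathcal M}
\newcommand{\Hyp}{\mathcal H}
\newcommand{\Tor}{\mathcal I}
\newcommand{\Match}{\mathcal A}
\newcommand{\PMC}{\mathcal Z}
\newcommand{\DT}{\boxtimes}
\newcommand{\co}{\colon}
\newcommand{\bdy}{\partial}
\newcommand{\nm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{The Heegaard Floer homology of a random three-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gluing two handlebodies of genus at least two by a random word in the mapping class group produces a random three-manifold. We prove that the dimension of its Heegaard Floer homology grows at a definite exponential rate, strictly faster than the order of its first homology. In particular, the probability of obtaining an L-space is exponentially small. The result applies to random homology spheres, where it shows that the Heegaard Floer Poincar\'e conjecture holds generically, and to branched double covers of random plats. The proof rests on two facts about Floer homology: a bound for the rank of any gluing in terms of gluings to crossingless matchings, and an approximate product formula for long Dehn twists.
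\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed, connected, oriented three-manifold. Write $|H_1(M)|$ for the order of its first homology, or for zero if that group is infinite. The dimension of the Heegaard Floer homology $\HFa(M)$, taken with coefficients in $\Field$, is at least $|H_1(M)|$. A rational homology sphere for which equality holds is called an \emph{L-space}. For the double cover $\Sigma(L)$ of $S^3$ branched along a link $L$, the spectral sequence of~\cite{OS05} supplies an upper bound as well:

\begin{theorem}[Ozsv\'ath--Szab\'o]\label{thm:OS}
Every link $L$ satisfies $\det(L)\leq \dim\HFa(\Sigma(L))\leq\dim\rKh(L)$, where $\rKh$ is reduced Khovanov homology over $\Field$.
\end{theorem}

Lipshitz, Ozsv\'ath and Thurston computed this spectral sequence from a plat presentation of $L$, by tensoring together one bimodule for each letter of the braid word~\cite{LOT:DCov1,LOT:DCov2}. They computed $\HFa(M)$ for any $M$ in a similar way from a word in the mapping class group~\cite{LOT4}. These algorithms do not say how large the answer is for a typical word, or even whether it typically exceeds $|H_1(M)|$. Small examples are a poor guide: nearly half of the roughly $300{,}000$ hyperbolic rational homology spheres in Dunfield's census are L-spaces~\cite{Dunfield}.

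In this paper we determine the typical behavior, in the model of Dunfield and W.~Thurston~\cite{DT}. Fix a closed, oriented surface $F$ of genus $g\geq2$, with mapping class group $\MCG$. A \emph{handlebody} will mean an oriented handlebody $X$ together with an identification of $\bdy X$ with $F$. The group $\MCG$ acts transitively on handlebodies, and any two of them determine a closed manifold
\[
M(X,Y)=-X\cup_F Y.
\]
Present $F$ as a double cover of $S^2$ branched at $2g+2$ points on the equator. Let $\gamma_1,\dots,\gamma_{2g+1}$ be the curves lying over the arcs between consecutive branch points, and let $\Hyp\subset\MCG$ be the hyperelliptic group, generated by the Dehn twists about them. Let $\Tor\subset\MCG$ be the Torelli group.

\begin{definition}
A probability measure $\mu$ on $\MCG$ is \emph{admissible} if it has finite support, and the semigroup generated by its support is a group $G$ which contains $\Hyp$ or contains $\Tor$.
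\end{definition}

Examples are the uniform measures on finite symmetric generating sets of $\MCG$, of $\Hyp$, and, for $g\geq3$, of $\Tor$ (which is finitely generated~\cite{Johnson}). Let $w_n=s_1\cdots s_n$, where the $s_i$ are independent with law $\mu$, and set $M_n=M(X,w_nY)$.

\begin{theorem}\label{thm:Main}
Let $\mu$ be admissible. There are constants $C,c>0$ such that, for all handlebodies $X$ and $Y$ and all $n\geq1$,
\[
\Prob\Bigl[\,\dim\HFa(M_n)\geq e^{cn}\max\{1,|H_1(M_n)|\}\,\Bigr]\geq 1-Ce^{-cn}.
\]
In particular, $M_n$ is an L-space with probability at most $Ce^{-cn}$.
\end{theorem}

The constants do not depend on $X$ or $Y$. Thus L-spaces are exponentially rare among the random perturbations of any Heegaard splitting of genus $g$, however complicated. The dimension also obeys a law of large numbers:

\begin{theorem}\label{thm:Rate}
Let $\mu$ be admissible. There are numbers $\eta>\lambda\geq0$, depending only on $\mu$, such that for all $X$ and $Y$, almost surely
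\[
\lim_{n\to\infty}\frac1n\log\dim\HFa(M_n)=\eta
\qquad\text{and}\qquad
\limsup_{n\to\infty}\frac1n\log\max\{1,|H_1(M_n)|\}\leq\lambda .
\]
\end{theorem}

Ozsv\'ath and Szab\'o conjectured that the only irreducible integer homology spheres which are L-spaces are $S^3$ and the Poincar\'e sphere. This is known for toroidal manifolds~\cite{Eftekhary,HRW}. Taking $G=\Tor$ shows that it holds generically.

\begin{corollary}\label{cor:Spheres}
Let $g\geq3$, let $\mu$ be admissible with $G=\Tor$, and suppose $M(X,Y)=S^3$. With probability at least $1-Ce^{-cn}$, the integer homology sphere $M_n$ satisfies $\dim\HFa(M_n)\geq e^{cn}$.
\end{corollary}

Taking $G=\Hyp$ describes the limit of the spectral sequence for a typical plat.

\begin{corollary}\label{cor:Plats}
Fix $k\geq3$. Let $L_n$ be the plat closure of a product of $n$ braids on $2k$ strands, chosen independently and uniformly from the standard generators and their inverses. With probability at least $1-Ce^{-cn}$,
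\[
\dim\rKh(L_n)\geq\dim\HFa(\Sigma(L_n))\geq e^{cn}\max\{1,\det(L_n)\}.
\]
\end{corollary}

Finally, for random manifolds the size of Floer homology is tied to hyperbolic volume.

\begin{corollary}\label{cor:Volume}
Let $\mu$ be admissible and symmetric with $G=\MCG$, and let $X=Y$. Then $\log\dim\HFa(M_n)/\vol(M_n)$ converges almost surely to a positive constant.
\end{corollary}

\subsection{Description of the argument}
The number $|H_1(M(X,wY))|$ is the absolute value of a matrix coefficient of $w$, so it can be studied with the theory of random matrix products. The number $\dim\HFa(M(X,wY))$ comes with no such description. We show that it nevertheless behaves enough like a matrix coefficient.

It is convenient to work with the \emph{generic rank} $r(M)$, the dimension of $\HFa(M)$ with generic twisted coefficients. This equals $\dim\HFa(M)$ for rational homology spheres. Write $r(X,Y)=r(M(X,Y))$. Let $\Match$ be the finite set of handlebodies obtained as double covers of the ball branched along crossingless matchings of the $2g+2$ points, and put
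\begin{equation}\label{eq:Norm}
\nm X=\sum_{A\in\Match}r(X,A).
\end{equation}
The first ingredient is a substitute for the Cauchy--Schwarz inequality. It says that the crossingless matchings control all Heegaard splittings, hyperelliptic or not.

\begin{theorem}\label{thm:Product}
There is a constant $K$, depending only on $g$, such that all handlebodies $X$ and $Y$ satisfy
\[
\dim\HFa(M(X,Y))\leq K\,\nm X\,\nm Y .
\]
\end{theorem}

The second ingredient is that a long multitwist behaves like a matrix of rank one. If $\tau$ is the product of the twists about a complete system of meridians of a handlebody $T$, then Proposition~\ref{prop:RankOne} says
\[
r(X,\tau^NY)=N^g\,r(X,T)\,r(T,Y)+O\bigl(N^{g-1}\nm X\,\nm Y\bigr).
\]
So if one conjugate of $\tau^N$ occurs in a word, and it is in general position with respect to everything on its left and everything on its right, then the Floer homology is large. A long random word contains many such conjugates. Most are in general position on the left, and most are in general position on the right, so some are both. It follows that the rank is nearly multiplicative along a random word, which gives the growth rate $\eta$. The strict inequality $\eta>\lambda$ comes from twists about separating curves, which change Floer homology without changing first homology.

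\subsection{Further remarks}
Random Heegaard splittings are hyperbolic~\cite{Maher}, their volumes grow linearly~\cite{Viaggi}, and their first homology grows exponentially~\cite{Baik}. The Casson invariants of random homology spheres were studied in~\cite{LMW}. For Heegaard Floer homology, to our knowledge, it was not previously known that the probability of an L-space tends to zero. The L-space conjecture~\cite{BGW} (see~\cite{BGH} for recent work) now predicts that a random three-manifold has a taut foliation and a left-orderable fundamental group. We prove neither statement. It would also be interesting to know whether $\dim\rKh(L_n)$ has a growth rate, and whether it exceeds $\eta$.

Several of the tools have precedents. Proposition~\ref{prop:Filling} is a twisted form of the exact triangle for $1/N$ surgery from~\cite{OS04}, which Hedden and Mark used to obtain linear lower bounds on rank~\cite{HeddenMark}. Such linear growth is also visible in the immersed curves of~\cite{HRW}. The case $N=1$ is the mapping cone description of a Dehn twist in~\cite{LOT:DCov1}, and our proof follows the one given there. Theorem~\ref{thm:Product} is a quantitative relative of Auroux's generation theorem~\cite{Auroux}, and of the finite generation of the monopole category announced by Baldwin and Bloom. The proof of Lemma~\ref{lem:Knot} is close to an argument of Baldwin and Vela-Vick~\cite{BVV}. The probabilistic part is modeled on the theory of random matrices~\cite{FK,Guivarch,AMS}, on the Schottky sets of~\cite{BMSS,Gouezel}, and on the deviation inequalities of~\cite{MathieuSisto}.

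\subsection{Organization}
Section~\ref{sec:Generic} defines the generic rank, and Section~\ref{sec:Surgery} estimates how it changes under surgery. Theorem~\ref{thm:Product} is proved in Section~\ref{sec:Matchings}. Section~\ref{sec:Twists} treats long twists, and Section~\ref{sec:Random} treats random words. In Section~\ref{sec:Together} we compare with first homology, prove the remaining statements above, and give an example.

Throughout, $C$ and $c$ denote positive constants which may change from line to line. They may depend on $g$, on $\mu$ and on auxiliary choices, but never on $X$, $Y$, $N$ or the length of a word.

\section{The generic rank}\label{sec:Generic}

The totally twisted Heegaard Floer complex of $M$ is a finitely generated free complex over $\Field[H_2(M)]$; see~\cite[Section 8]{OS04}. A homomorphism $\chi\co H_2(M)\to\kk^\times$, where $\kk$ is a field of characteristic two, specializes it to a complex over $\kk$ with homology $\HFa(M;\chi)$. Call $\chi$ \emph{generic} if the induced map $\Field[H_2(M)]\to\kk$ is injective. All generic characters give the same dimension, namely the one obtained over the field of fractions of $\Field[H_2(M)]$.

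\begin{definition}
The \emph{generic rank} of $M$ is $r(M)=\dim_\kk\HFa(M;\chi)$, for $\chi$ generic.
\end{definition}

Generic characters arise as follows. Suppose that loops $\ell_1,\dots,\ell_e$ span $H_1(M;\QQ)$, and that $t_1,\dots,t_e\in\kk$ are algebraically independent over $\Field$. Then $\chi(S)=\prod_i t_i^{\ell_i\cdot S}$ is generic. It remains generic after multiplication by a character whose values are roots of unity. If $\ell_i$ is dual to a circle $\beta_i$ of a Heegaard diagram, the twisting is implemented by marking a point on $\beta_i$ and weighting each holomorphic curve by $t_i$ raised to the multiplicity of its boundary at that point.

\begin{lemma}\label{lem:Basic}
The generic rank has the following properties.
\begin{enumerate}
\item $|H_1(M)|\leq r(M)\leq\dim\HFa(M)$, and $r(M)=\dim\HFa(M)$ if $b_1(M)=0$.
\item $r(-M)=r(M)$ and $r(M\#M')=r(M)\,r(M')$.
\item $r(S^1\times S^2)=0$.
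\end{enumerate}
\end{lemma}
\begin{proof}
The rank of a matrix cannot increase under specialization, so $r(M)\leq\dim\HFa(M)$. If $b_1(M)=0$ there is no twisting, and $|H_1(M)|$ is the Euler characteristic. Reversing orientation dualizes the complex, and a connected sum of diagrams at their basepoints gives the tensor product of the complexes. For $S^1\times S^2$ there are two generators, joined by a differential $1+t$.
\end{proof}

It follows that $r(X,Y)=r(Y,X)$. Clearly also $r(wX,wY)=r(X,Y)$ for $w\in\MCG$. We will need one non-vanishing theorem, and only for the case $G\supset\Tor$.

\begin{proposition}[Ni~\cite{Ni}, Alishahi--Lipshitz~\cite{AL}]\label{prop:Nonzero}
If $M$ contains no non-separating two-sphere, then $r(M)\neq0$.
\end{proposition}

\section{Surgery inequalities}\label{sec:Surgery}

\begin{proposition}\label{prop:Filling}
Let $Z$ be a compact, connected, oriented three-manifold with torus boundary, and let $x,y$ be a basis of $H_1(\bdy Z)$. For every $N\in\ZZ$, the Dehn fillings of $Z$ satisfy
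\[
\bigl|\,r(Z(x+Ny))-|N|\,r(Z(y))\,\bigr|\leq r(Z(x)).
\]
\end{proposition}

\begin{proof}
We use bordered Floer homology~\cite{LOT1}. In the torus algebra, the non-zero products of non-idempotent generators are
\[
\rho_1\rho_2=\rho_{12},\qquad\rho_2\rho_3=\rho_{23},\qquad\rho_1\rho_{23}=\rho_{12}\rho_3=\rho_{123}.
\]
Let $N\geq1$, and consider the following type $D$ structures, with indices read modulo $N$:
\begin{align*}
D_x&:\quad \delta(a)=\rho_{12}\,a;\\
D_y(s)&:\quad \delta(v)=s\,\rho_{23}\,v;\\
D_N&:\quad \delta(a)=\rho_1v_1+\rho_3v_2,\qquad\delta(v_1)=0,\qquad\delta(v_i)=\rho_{23}v_{i+1}\ \ (2\leq i\leq N).
\end{align*}
These come from genus one diagrams for solid tori~\cite[Chapter 11]{LOT1}; in the second, $s$ is the weight of a marked point on the $\beta$-circle. Parametrize $\bdy Z$ so that the first two solid tori give the fillings $Z(x)$ and $Z(y)$. The third then gives $Z(x\pm Ny)$, with a sign which is reversed by reversing the orientation of $Z$. By Lemma~\ref{lem:Basic}(2), it suffices to prove the inequality for this filling.

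Put $v_1'=v_1+\rho_2a$, and $v_i'=v_i$ for $2\leq i\leq N$. In the new basis, $D_N$ is given by
\[
\delta(a)=\rho_{12}\,a+\rho_1v_1'+\rho_3v_2',\qquad \delta(v_i')=\rho_{23}v_{i+1}'\quad\text{for all $i$}.
\]
So the $v_i'$ span a substructure, which is $D_y(s)$ reduced modulo $s^N-1$, and the quotient is $D_x$.

Choose an admissible bordered diagram for $Z$, and weight its $\beta$-circles by independent variables $t_1,\dots,t_e$. Let $\kk$ be the algebraic closure of $\Field(t_1,\dots,t_e)$, and let $\CFAa(Z;t)$ be the resulting bounded module over $\kk$. The loops dual to the $\beta$-circles generate $H_1(Z)$, and hence the first homology of every filling. By the twisted pairing theorem~\cite[Chapter 9]{LOT1}, the homologies of $\CFAa(Z;t)\DT D_x$ and $\CFAa(Z;t)\DT D_N$ therefore have dimensions $r(Z(x))$ and $r(Z(x\pm Ny))$.

The complex $E=\CFAa(Z;t)\DT D_y(s)$ is finitely generated and free over the principal ideal domain $\kk[s,s^{-1}]$. By the pairing theorem again, its homology has dimension $r(Z(y))$ over $\kk(s)$, and also when $s$ is set equal to any root of unity. So no elementary divisor of its differential vanishes at a root of unity, and the homology of $E/(s^N-1)E$ has dimension $N\,r(Z(y))$. The long exact sequence of
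\[
0\to E/(s^N-1)E\to\CFAa(Z;t)\DT D_N\to\CFAa(Z;t)\DT D_x\to0
\]
gives the result.
\end{proof}

\begin{remark}
The twisting is needed. If $Z$ is a solid torus with meridian $y$, then $\HFa(Z(y))$ has dimension two, while every $Z(x+Ny)$ is $S^3$.
\end{remark}

Taking $N=\pm1$ shows that, for three slopes which are pairwise at distance one, each generic rank is at most the sum of the other two. We call this the \emph{triangle inequality}. Here is the version of Proposition~\ref{prop:Filling} for links.

\begin{corollary}\label{cor:Link}
Consider a link in $M$ with components indexed by $I$, meridians $x_i$ and framings $y_i$. Let $M(N)$ be the result of surgery along all the slopes $x_i+Ny_i$. For $S\subset I$, let $M_S$ be the result of surgery along the slopes $y_i$ with $i\in S$. Then
\[
\bigl|\,r(M(N))-|N|^{|I|}\,r(M_I)\,\bigr|\leq\sum_{S\subsetneq I}|N|^{|S|}\,r(M_S).
\]
\end{corollary}
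\begin{proof}
We induct on $|I|$. Choose $i\in I$, and let $M'(N)$ and $M''(N)$ be obtained from $M(N)$ by changing the slope on the $i$th component to $y_i$ and to $x_i$, respectively. By Proposition~\ref{prop:Filling}, $r(M(N))$ differs from $|N|\,r(M'(N))$ by at most $r(M''(N))$. By induction, $r(M''(N))$ is at most the sum of the terms with $i\notin S$, and $|N|\,r(M'(N))$ differs from $|N|^{|I|}r(M_I)$ by at most the sum of the terms with $i\in S\neq I$.
\end{proof}

Let $\tau_\gamma$ be the Dehn twist about a curve $\gamma\subset F$. Then $M(X,\tau_\gamma^NY)$ is obtained from $M(X,Y)$ by surgery on $\gamma$ with slope $x+Ny$, where $x$ is the meridian and $y$ is the surface framing, suitably oriented. Applying Proposition~\ref{prop:Filling} to the basis $x+N'y$, $y$ gives the following.

\begin{corollary}\label{cor:OneTwist}
Given $X$, $Y$ and $\gamma$, put $f(N)=r(X,\tau_\gamma^NY)$. There is a number $\sigma\geq0$ with $\bigl|f(N)-|N-N'|\,\sigma\bigr|\leq f(N')$ for all integers $N$ and $N'$.\qed
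\end{corollary}

\section{Crossingless matchings}\label{sec:Matchings}

In this section we prove Theorem~\ref{thm:Product}. The pairing theorem bounds $\dim\HFa(M(X,Y))$ by the sizes of the bordered invariants of $X$ and $Y$, and these are sums of sutured Floer groups. The work is to bound those groups by the ranks of closed manifolds.

\subsection{Tangles and knots}

\begin{lemma}\label{lem:Tangle}
Let $W$ be the double cover of the ball branched along a tangle with the given $2g+2$ endpoints, possibly with closed components. There is a constant $C_W$ with $r(-X\cup_FW)\leq C_W\nm X$ for every handlebody $X$.
\end{lemma}
\begin{proof}
Choose a diagram of the tangle. A small ball around a crossing lifts to a solid torus, and the crossing and its two resolutions correspond to three fillings pairwise at distance one. By the triangle inequality, $r(-X\cup W)$ is at most the sum of $r(-X\cup W_v)$ over the complete resolutions $v$. If $v$ has a closed component, then $W_v$ has an $S^1\times S^2$ summand and the term vanishes. Otherwise $W_v\in\Match$.
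\end{proof}

\begin{lemma}\label{lem:Knot}
Let $J$ be a null-homologous knot in a rational homology sphere $M$, bounding a surface of genus $h\geq1$. Let $M'$ be the result of $+1$ or $-1$ surgery on $J$. Then
\[
2\dim\HFKa(M,J,h)\leq(2h+1)\,r(M)+r(M').
\]
\end{lemma}
\begin{proof}
We use the knot Floer complex of~\cite{OS:Knots,Rasmussen}, summed over all spin$^c$ structures on $M$. Let $\mathcal C$ be a reduced model, so that the differential strictly lowers the filtration by pairs $(i,j)$. By the adjunction inequality, $\mathcal C$ is supported where $|j-i|\leq h$. Put
\[
B=\mathcal C\{i=0\},\qquad A_s=\mathcal C\{\max(i,j-s)=0\},\qquad E=\mathcal C\{i=0,\ j\leq h-1\}.
\]
Let $V$ and $V'$ be the parts of $\mathcal C$ at $(0,h)$ and at $(-1,h-1)$. Both have zero differential and dimension $a=\dim\HFKa(M,J,h)$. There are short exact sequences
\[
0\to E\to B\to V\to0,\qquad 0\to V'\to A_{h-1}\to E\to0,
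\]
with connecting maps $\phi\co V\to H(E)$ and $\psi\co H(E)\to V'$. Since $\mathcal C$ vanishes at $(-1,h)$, the sum $V\oplus E\oplus V'$ is a subquotient complex of $\mathcal C$, and the equation $\bdy^2=0$ gives $\psi\circ\phi=0$. Hence $\rank\phi+\rank\psi\leq\dim H(E)$, and
\begin{equation}\label{eq:TwoTriangles}
\dim H(B)+\dim H(A_{h-1})=2a+2\dim H(E)-2\rank\phi-2\rank\psi\geq2a .
\end{equation}

Now $\dim H(B)=r(M)$, and likewise $\dim H(A_s)=r(M)$ for $|s|\geq h$. Write $M^p$ for the result of $p$-surgery on $J$. For large odd $p$, the large surgery formula~\cite[Theorem 4.4]{OS:Knots} identifies $\HFa(M^p)$ with the sum of the $H(A_s)$ over $|s|<p/2$. So
\[
\dim H(A_{h-1})+(p-2h+1)\,r(M)\leq r(M^p).
\]
On the other hand, Proposition~\ref{prop:Filling} and the triangle inequality give
\[
r(M^p)\leq p\,r(M)+r(M^0)\leq(p+1)\,r(M)+r(M').
\]
Thus $\dim H(A_{h-1})\leq2h\,r(M)+r(M')$. Substitute this into~\eqref{eq:TwoTriangles}.
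\end{proof}

\subsection{Sutured handlebodies}
In this subsection, $F'$ is a surface of even genus $2h\geq2$ with a hyperelliptic involution $\iota$, and handlebodies have boundary $F'$. A handlebody is \emph{symmetric} if it is a double cover of the ball, branched along a tangle, whose covering involution restricts to $\iota$. A curve $\Gamma\subset F'$ is \emph{good} if it cuts $F'$ into two surfaces $R$ and $R'$ of genus $h$, each preserved by $\iota$ with quotient a disk.

\begin{proposition}\label{prop:Sutured}
For each good curve $\Gamma$ there is a finite set $\mathcal W$ of symmetric handlebodies such that every handlebody $X'$ satisfies
\[
\dim\SFH(X',\Gamma)\leq(h+1)\sum_{W\in\mathcal W}r(X',W).
\]
\end{proposition}
\begin{proof}
Let $\varphi\co R\to R'$ be an orientation-reversing homeomorphism which fixes $\Gamma$ and commutes with $\iota$. Such maps exist, because both quotients are disks with $2h+1$ branch points. Let $W_\varphi$ be the handlebody $R\times[0,1]$, with its two ends identified with $R$ and $R'$ by the identity and by $\varphi$. Both $W_\varphi$ and $\tau_\Gamma W_\varphi$ are symmetric.

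We claim that there is a finite set $\Phi$ of such maps so that, for each $X'$, some $M(X',W_\varphi)$ with $\varphi\in\Phi$ is a rational homology sphere. Each handlebody determines a Lagrangian subspace of $H_1(F';\CC)=H_1(R;\CC)\oplus H_1(R';\CC)$, the kernel of the map induced by inclusion. The condition is that the Lagrangian of $X'$ be transverse to that of $W_\varphi$, which is the graph of $-\varphi_*$. The graphs of anti-symplectic isomorphisms form a Zariski-open dense subset of the Lagrangian Grassmannian. We may precompose $\varphi$ with the lift of any braid on $2h+1$ strands, and these lifts have Zariski-dense image in $\mathrm{Sp}(2h,\CC)$~\cite{ACampo}. So the Lagrangians of the $W_\varphi$ are Zariski dense, and every Lagrangian is transverse to one of them. The loci of Lagrangians transverse to the various $W_\varphi$ thus form a Zariski-open cover of the Grassmannian. It has a finite subcover, which proves the claim.

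Given $X'$, choose such a $\varphi\in\Phi$, and view $\Gamma$ as a knot in $M=M(X',W_\varphi)$. It bounds the surface $R\times\{1/2\}$, and the complementary sutured manifold is $(-X',\Gamma)$. By a theorem of Juh\'asz~\cite[Theorem 1.5]{Juhasz}, $\SFH(-X',\Gamma)\cong\HFKa(M,\Gamma,h)$. The dimension of $\SFH$ is unchanged by reversing the orientation of the manifold or of the sutures~\cite{FJR}. Finally, $M(X',\tau_\Gamma W_\varphi)$ is obtained from $M$ by $\pm1$ surgery on $\Gamma$. So Lemma~\ref{lem:Knot} gives the result, with $\mathcal W=\{W_\varphi,\ \tau_\Gamma W_\varphi\mid\varphi\in\Phi\}$.
\end{proof}

\subsection{The antipodal pointed matched circle}
Let $\PMC$ be the pointed matched circle with $8h$ points, matched antipodally. The surface $F(\PMC)$ consists of a disk, $4h$ one-handles, and a second disk. Rotating the first disk by $\pi$ extends to an involution of $F(\PMC)$ which preserves each handle. It has one fixed point in each disk and in each handle, so it is hyperelliptic, and we identify $F(\PMC)$ with $F'$ equivariantly.

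For a set $S$ of $2h$ handles, let $R_S$ be the union of the first disk with those handles, and let $\Gamma_S=\bdy R_S$. An even number of antipodal handles gives a surface with connected boundary. So $R_S$ and its complement both have genus $h$. Each contains $2h+1$ fixed points, and hence $\Gamma_S$ is good.

\begin{lemma}\label{lem:Pairing}
Put $\nu(X')=\sum_S\dim\SFH(X',\Gamma_S)$. There is a constant $C$ such that $\dim\HFa(M(X',Y'))\leq C\,\nu(X')\,\nu(Y')$ for all handlebodies $X'$ and $Y'$.
\end{lemma}
\begin{proof}
The module $\CFAa(X')$ is the direct sum, as a complex, of its parts in the idempotents $I(S)$. The part in $I(S)$ has homology $\SFH(X',\Gamma_S)$, as observed by Zarev~\cite{Zarev}. To see this, take a bordered diagram, delete the $\alpha$-arcs not in $S$, and attach a band to the boundary to close up each arc in $S$. The result is a sutured diagram for $(X',\Gamma_S)$ with the same generators and the same differential. So the homology of $\CFAa(X')$ has dimension $\nu(X')$, and the same is true for $-X'$.

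By the pairing theorems~\cite{LOT1,LOT2},
\[
\CFa(M(X',Y'))\simeq\CFAa(-X')\DT\CFDDa(\mathbb I)\DT\CFAa(Y').
\]
Take the middle term from an admissible diagram for the identity map, so that it is bounded, and let $C$ be its number of generators. We may then replace the outer terms by homotopy equivalent $\mathcal A_\infty$-module structures on their homologies. The resulting complex has dimension at most $C\,\nu(X')\,\nu(Y')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Product}]
If $g$ is even, take $F'=F$, $X'=X$ and $Y'=Y$. If $g$ is odd, let $F'$ be the equivariant connected sum of $F$ with a torus at a fixed point. Put $X'=X\natural V_1$ and $Y'=Y\natural V_2$, where $V_1$ and $V_2$ are fixed solid tori with $-V_1\cup V_2=S^3$. In both cases $M(X',Y')=M(X,Y)$. By Lemma~\ref{lem:Pairing} and Proposition~\ref{prop:Sutured}, it suffices to show, for each fixed symmetric handlebody $W'$, that $r(X',W')\leq C\nm X$ and $r(Y',W')\leq C\nm Y$.

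For even $g$ this is Lemma~\ref{lem:Tangle}. For odd $g$, write $X'$ as the union of $X$ and the compression body $U=(F\times[0,1])\natural V_1$. The involution extends over $U$, with quotient $S^2\times[0,1]$. So $W=-U\cup_{F'}W'$ is the double cover of a ball branched along a tangle, and it does not depend on $X$. Since $M(X',W')=-X\cup_FW$, Lemma~\ref{lem:Tangle} applies again. The argument for $Y$ is the same.
\end{proof}

\subsection{Consequences}
Define the \emph{norm} of a mapping class $w$ by
\[
\nm w=\sum_{A,B\in\Match}r(A,wB)=\sum_{B\in\Match}\nm{wB}=\sum_{A\in\Match}\nm{w^{-1}A}.
\]

\begin{corollary}\label{cor:Norms}
For all handlebodies $X$ and $Y$ and all $v,w\in\MCG$, we have $\nm X\geq1$ and
\begin{gather*}
\nm{wX}\leq K\nm w\,\nm X,\qquad\nm{vw}\leq K\nm v\,\nm w,\\
r(X,wY)\leq\dim\HFa(M(X,wY))\leq K^2\nm X\,\nm w\,\nm Y.
\end{gather*}
\end{corollary}
\begin{proof}
The number $\nm X$ is an integer. It is not zero, by Theorem~\ref{thm:Product} applied to a $Y$ with $M(X,Y)=S^3$. Next, $\nm{wX}=\sum_Ar(X,w^{-1}A)\leq K\nm X\,\nm w$. The other two statements follow from this one and Theorem~\ref{thm:Product}.
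\end{proof}

\section{Long twists}\label{sec:Twists}

Let $T\in\Match$ be the plat handlebody, in which $\gamma_1,\gamma_3,\dots,\gamma_{2g-1}$ bound a complete system of disks. Let $\tau\in\Hyp$ be the product of the twists about these $g$ disjoint curves. Fix an admissible measure $\mu$, with group $G$.

\subsection{The product formula}

\begin{proposition}\label{prop:RankOne}
For all handlebodies $X$ and $Y$ and all $N\neq0$,
\[
\bigl|\,r(X,\tau^NY)-|N|^g\,r(X,T)\,r(T,Y)\,\bigr|\leq C\,|N|^{g-1}\nm X\,\nm Y.
\]
\end{proposition}
\begin{proof}
Apply Corollary~\ref{cor:Link} to the link formed by the $g$ curves in $M(X,Y)$, with the surface framing. Surgery on all of them compresses $F$ to a sphere, and gives $M(X,T)\#M(T,Y)$. This manifold has generic rank $r(X,T)\,r(T,Y)$. It remains to bound the terms $r(M_S)$. By the triangle inequality, applied once for each curve in $S$,
\[
r(M_S)\leq\sum_{S'\subset S}r(X,\tau_{S'}Y),
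\]
where $\tau_{S'}$ is the product of the twists about the curves in $S'$. The right side is at most $C\nm X\,\nm Y$ by Corollary~\ref{cor:Norms}.
\end{proof}

\begin{lemma}\label{lem:Q}
For each $\epsilon>0$ there are $\kappa>0$ and $Q\in\MCG$ such that $uQu^{-1}\in G$ for all $u\in\Hyp$, and
\[
r(X,QY)\geq\kappa\bigl(r(X,T)\,r(T,Y)-\epsilon\nm X\,\nm Y\bigr)\quad\text{for all $X$ and $Y$.}
\]
\end{lemma}
\begin{proof}
If $G\supset\Hyp$, take $Q=\tau^N$ for large $N$.

Suppose $G\supset\Tor$. We first find $f\in\Tor$ with $r(T,fT)\neq0$. The circle bundle over the torus with Euler number one has Heegaard genus and first Betti number equal to two, and for the three-torus both equal three. A connected sum of such manifolds therefore has a splitting $M(T,f_0T)$ of genus $g$, with $b_1=g$ and with no non-separating sphere. Its generic rank is non-zero by Proposition~\ref{prop:Nonzero}. Since $b_1=g$, the map $f_0$ preserves the kernel of $H_1(F)\to H_1(T)$. Every element of $\mathrm{Sp}(2g,\ZZ)$ preserving this kernel is induced by a diffeomorphism of $T$~\cite{Birman}. So $f_0T=fT$ for some $f\in\Tor$.

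Now let $Q=\tau^Nf\tau^{-N}$, all of whose conjugates lie in $\Tor$. Put $Y_N=f\tau^{-N}Y$. Proposition~\ref{prop:RankOne} and Corollary~\ref{cor:Norms} give $\nm{Y_N}\leq CN^g\nm Y$ and
\[
r(T,Y_N)=r(f^{-1}T,\tau^{-N}Y)=N^g\,r(T,fT)\,r(T,Y)+O\bigl(N^{g-1}\nm Y\bigr).
\]
Applying Proposition~\ref{prop:RankOne} to $X$ and $Y_N$, we obtain
\[
r(X,QY)=N^{2g}\,r(T,fT)\,r(X,T)\,r(T,Y)+O\bigl(N^{2g-1}\nm X\,\nm Y\bigr).
\]
Take $N$ large.
\end{proof}

\subsection{General position}
The product formula is useful when $r(X,T)$ is a definite fraction of $\nm X$. The next lemma produces a finite family of translates of $T$, most of which have this property for any given $X$.

\begin{lemma}\label{lem:Position}
For each $\epsilon>0$ there are $\delta>0$ and a finite family $(u_i)_{i\in I}$ in $\Hyp$ with the following property. For every handlebody $X$, the inequality $r(X,u_iT)\geq\delta\nm X$ fails for at most $\epsilon|I|$ indices $i$.
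\end{lemma}
\begin{proof}
First consider a function $f$ as in Corollary~\ref{cor:OneTwist}, an integer $R\geq1$, and $e\in\{0,\pm1\}$. Put $a=f(e)/(2R+3)$. We claim that at most one $N\in\{1,\dots,R\}$ has $f(N)<a$. If $N$ and $N'$ were two such values, then $\sigma\leq f(N)+f(N')<2a$, and so
\[
f(e)\leq f(N)+|e-N|\,\sigma<a+2(R+1)a=f(e),
\]
a contradiction.

Every crossingless matching is obtained from the plat matching by a braid. By concatenating the corresponding words, we find curves $c_1,\dots,c_b$ among the $\gamma_j$ such that, writing
\[
u(N_1,\dots,N_b)=\tau_{c_1}^{N_1}\cdots\tau_{c_b}^{N_b},
\]
every $A\in\Match$ has the form $u(e_1,\dots,e_b)T$ with $e_j\in\{0,\pm1\}$. Choose $R\geq b/\epsilon$, and let the family consist of the $u(N_1,\dots,N_b)$, indexed by $I=\{1,\dots,R\}^b$.

Given $X$, choose $e_1,\dots,e_b$ with $r(X,u(e_1,\dots,e_b)T)\geq\nm X/|\Match|$. Replace $e_1,\dots,e_b$, one at a time, by independent uniform elements of $\{1,\dots,R\}$. As a function of any one exponent, the rank is of the type just considered. So at each step, except with conditional probability at most $1/R$, it drops by a factor of at most $2R+3$. The lemma follows, with $\delta=(2R+3)^{-b}/|\Match|$.
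\end{proof}

The following summary is all that the next section requires from this one.

\begin{proposition}\label{prop:Schottky}
There are $\delta'>0$, an integer $\ell\geq1$, and a finite family $(P_i)_{i\in I}$ of products of exactly $\ell$ elements of $\supp\mu$, with the following property. Each handlebody $X$ determines a set $B(X)\subset I$ with $|B(X)|\leq|I|/10$, and
\[
r(X,P_iY)\geq\delta'\,\nm X\,\nm Y\qquad\text{whenever $i\notin B(X)\cup B(Y)$.}
\]
\end{proposition}
\begin{proof}
The identity is a product of $p$ elements of $\supp\mu$ for some $p\geq1$. Apply Lemma~\ref{lem:Position} with $\epsilon=1/(10p)$, and let $B(X)$ be the set of indices where its inequality fails. By Corollary~\ref{cor:Norms}, there is a $C_0$ with $\nm{u_i^{-1}X}\leq C_0\nm X$ for all $i$ and $X$. Apply Lemma~\ref{lem:Q} with $\epsilon=\delta^2/(2C_0^2)$, and put $P_i=u_iQu_i^{-1}\in G$. For $i\notin B(X)\cup B(Y)$,
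\begin{align*}
r(X,P_iY)&=r(u_i^{-1}X,\,Qu_i^{-1}Y)\\
&\geq\kappa\bigl(r(X,u_iT)\,r(u_iT,Y)-\tfrac12\delta^2\nm X\,\nm Y\bigr)\geq\tfrac12\kappa\delta^2\,\nm X\,\nm Y.
\end{align*}
Write each $P_i$ as a word in $\supp\mu$. At least $|I|/p$ of these words have the same length modulo $p$. Discard the others, and pad the remaining words to a common length.
\end{proof}

\section{Random words}\label{sec:Random}

By Corollary~\ref{cor:Norms}, there is a constant $L\geq1$ such that an element of $\supp\mu$, or its inverse, changes the norm of a handlebody by a factor of at most $L$. From the two expressions for $\nm w$ as a sum of such norms, multiplying $w$ on either side by such an element also changes $\nm w$ by a factor of at most $L$.

\subsection{Cancellation is unlikely}

\begin{proposition}\label{prop:Key}
For all handlebodies $X$ and $Y$ and all $m\geq1$,
\[
\Prob\bigl[\,r(X,w_mY)\geq e^{-Cm}\nm X\,\nm Y\,\bigr]\geq1-Ce^{-cm}.
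\]
\end{proposition}
\begin{proof}
Let $\mu_0$ be the law of $P_i$ for $i$ uniform in $I$. By Proposition~\ref{prop:Schottky}, the law of $w_\ell$ has the form $q\mu_0+(1-q)\mu_1$, for some $q>0$ and some probability measure $\mu_1$. Divide $w_m$ into $\lfloor m/\ell\rfloor$ blocks of length $\ell$ and a remainder. Generate each block by tossing a coin which selects $\mu_0$ with probability $q$ and $\mu_1$ otherwise. Condition on the coins, on the blocks drawn from $\mu_1$, and on the remainder. Then
\[
w_m=v_0P_{i_1}v_1P_{i_2}\cdots P_{i_k}v_k,
\]
where the $v_j$ are fixed and $i_1,\dots,i_k$ are independent and uniform in $I$. For $1\leq j\leq k$, set
\[
X_j=(v_0P_{i_1}\cdots P_{i_{j-1}}v_{j-1})^{-1}X,\qquad Y_j=v_jP_{i_{j+1}}\cdots P_{i_k}v_kY,
\]
so that $r(X,w_mY)=r(X_j,P_{i_j}Y_j)$. Call $j$ \emph{left bad} if $i_j\in B(X_j)$, and \emph{right bad} if $i_j\in B(Y_j)$. If some $j$ is neither, then
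\[
r(X,w_mY)\geq\delta'\nm{X_j}\,\nm{Y_j}\geq\delta'L^{-m}\nm X\,\nm Y,
\]
which is the desired estimate.

The handlebody $X_j$ depends only on $i_1,\dots,i_{j-1}$. Given these, $j$ is left bad with probability at most $1/10$. So any prescribed set of $a$ indices is entirely left bad with probability at most $10^{-a}$. Hence the probability that at least $k/2$ indices are left bad is at most $2^k10^{-k/2}=\theta^k$, where $\theta=2/\sqrt{10}<1$. Revealing the $i_j$ in the opposite order gives the same bound for right bad indices. If neither of these events occurs, some index is neither left bad nor right bad. Averaging over the coins, the probability of failure is at most
\[
2\,\Ex\bigl[\theta^k\bigr]=2\bigl(1-q(1-\theta)\bigr)^{\lfloor m/\ell\rfloor}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:Junction}
For every $v\in\MCG$ and $1\leq m\leq n$, each of the inequalities
\[
\nm{vw_n}\geq e^{-Cm}\nm v\,\nm{w_n}\qquad\text{and}\qquad\nm{w_nv}\geq e^{-Cm}\nm{w_n}\,\nm v
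\]
holds with probability at least $1-Ce^{-cm}$.
\end{lemma}
\begin{proof}
Write $w_n=w_mw'$, and condition on $w'$, which is independent of $w_m$. Choose $A,B\in\Match$ with $\nm{v^{-1}A}\geq\nm v/|\Match|$ and $\nm{w'B}\geq\nm{w'}/|\Match|$. We have $\nm{vw_n}\geq r(v^{-1}A,w_mw'B)$ and $\nm{w'}\geq L^{-m}\nm{w_n}$, so the first inequality follows from Proposition~\ref{prop:Key}. For the second, use the last $m$ letters of $w_n$ instead.
\end{proof}

\subsection{The growth rate}

\begin{proposition}\label{prop:Growth}
There are constants $\eta$ and $C_1$ with $\bigl|\Ex\log\nm{w_n}-n\eta\bigr|\leq C_1$ for all $n\geq1$. For each $\epsilon>0$,
\[
\Prob\bigl[\,\bigl|\log\nm{w_n}-n\eta\bigr|>\epsilon n\,\bigr]\leq Ce^{-cn}.
\]
\end{proposition}
\begin{proof}
Put $a_n=\Ex\log\nm{w_n}$. For $v\in\MCG$, consider
\[
\Delta=\log\nm v+\log\nm{w_n}-\log\nm{vw_n}.
\]
We always have $-\log K\leq\Delta\leq2n\log L+\log\nm1$. Together with Lemma~\ref{lem:Junction}, this gives $\Prob[\Delta>Cm]\leq Ce^{-cm}$ for all $m\geq1$. So there is a $C_1$, independent of $v$ and $n$, with
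\begin{equation}\label{eq:Additive}
\bigl|\,\Ex\log\nm{vw_n}-\log\nm v-a_n\,\bigr|\leq C_1.
\end{equation}
Taking $v$ to be an independent copy of $w_m$ gives $|a_{m+n}-a_m-a_n|\leq C_1$. By Fekete's lemma, applied to $a_n+C_1$ and to $a_n-C_1$, the limit $\eta=\lim a_n/n$ exists and $|a_n-n\eta|\leq C_1$.

Given $\epsilon$, choose $b\geq4C_1/\epsilon$. The increments $\log\nm{w_{(j+1)b}}-\log\nm{w_{jb}}$ are bounded in absolute value by $b\log L$. By~\eqref{eq:Additive}, the conditional expectation of each, given the first $jb$ letters, lies within $2C_1\leq\epsilon b/2$ of $b\eta$. The second statement now follows from the Azuma--Hoeffding inequality.
\end{proof}

\begin{proposition}\label{prop:TwoSided}
For each $\epsilon>0$, all handlebodies $X$ and $Y$, and all $n$, with probability at least $1-Ce^{-cn}$ we have
\[
e^{(\eta-\epsilon)n}\nm X\,\nm Y\leq\dim\HFa(M(X,w_nY))\leq e^{(\eta+\epsilon)n}\nm X\,\nm Y.
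\]
\end{proposition}
\begin{proof}
By enlarging $C$ we may assume that $n$ is large. The upper bound follows from Corollary~\ref{cor:Norms} and Proposition~\ref{prop:Growth}.

For the lower bound, let $m=\lfloor\epsilon'n\rfloor$ for a small $\epsilon'>0$, and write $w_n=uvu'$, where $u$ and $u'$ have $m$ letters each. Given $v$, choose $A\in\Match$ with $\nm{v^{-1}A}\geq\nm v/|\Match|$. Apply Proposition~\ref{prop:Key} to $u'$, given $v$, and then to $u$, given $v$ and $u'$. With probability at least $1-Ce^{-cm}$,
\[
\nm{vu'Y}\geq r(v^{-1}A,u'Y)\geq e^{-Cm}\nm v\,\nm Y
\qquad\text{and}\qquad
r(X,w_nY)\geq e^{-Cm}\nm X\,\nm{vu'Y}.
\]
Since $\nm v\geq L^{-2m}\nm{w_n}$, we get $r(X,w_nY)\geq e^{-Cm}\nm X\,\nm{w_n}\,\nm Y$. The constant $C$ here does not depend on $\epsilon'$. Choose $\epsilon'$ with $C\epsilon'<\epsilon/2$, and apply Proposition~\ref{prop:Growth} with $\epsilon/2$.
\end{proof}

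\section{Putting it all together: comparing with first homology}\label{sec:Together}

For a handlebody $X$, let $[X]\in\Lambda^gH_1(F;\RR)$ be the wedge product of a complete system of meridians, which is well defined up to sign. The wedge pairing $\langle\cdot,\cdot\rangle$ on $\Lambda^gH_1(F;\RR)$ satisfies
\[
|H_1(M(X,Y))|=\bigl|\langle[X],[Y]\rangle\bigr|.
\]
Let $V$ be the span of the classes $[X]$, modulo the kernel of the pairing on that span. Then $V\neq0$, and $\MCG$ acts on $V$ preserving a non-degenerate form. Fix a norm on $V$, and let $|w|\geq1$ be the operator norm of $w$.

Choose handlebodies $X_i$ whose classes form a basis of $V$. By Lemma~\ref{lem:Basic}(1) and Corollary~\ref{cor:Norms}, the norm of $[X]$ is at most $C\max_ir(X,X_i)\leq C\nm X$. Similarly, $|w|\leq C\max_{i,j}r(X_i,wX_j)$. So there is a constant $C_2$ with
\begin{equation}\label{eq:Homology}
|w|\leq e^{C_2}\nm w\qquad\text{and}\qquad|H_1(M(X,wY))|\leq C\,\nm X\,|w|\,\nm Y.
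\end{equation}
The sequence $\Ex\log|w_n|$ is subadditive. Define
\[
\lambda=\lim_{n\to\infty}\frac1n\,\Ex\log|w_n|=\inf_n\frac1n\,\Ex\log|w_n|\geq0.
\]
Cutting $w_n$ into independent blocks of a large fixed length and applying Hoeffding's inequality gives, for each $\epsilon>0$,
\begin{equation}\label{eq:Lambda}
\Prob\bigl[\,|w_n|>e^{(\lambda+\epsilon)n}\,\bigr]\leq Ce^{-cn}.
\end{equation}

\begin{lemma}\label{lem:Separating}
The group $G$ contains elements of arbitrarily large norm which act trivially on $H_1(F)$.
\end{lemma}
\begin{proof}
Let $\gamma$ be the boundary of a neighborhood of $\gamma_1\cup\gamma_2$. Then $\tau_\gamma=(\tau_{\gamma_1}\tau_{\gamma_2})^6$ lies in both $\Hyp$ and $\Tor$, and hence in $G$. A neighborhood of the fiber surface of the trefoil gives a genus two splitting of $S^3$ on which the trefoil is a separating curve. Stabilizing, we find $X$ and $Y$ such that $M(X,Y)=S^3$ and $\gamma$ is a trefoil. Then $M(X,\tau_\gamma^NY)$ is a Brieskorn sphere $\Sigma(2,3,6N\pm1)$, for which $\HFa$ has dimension $2N\pm1$. By Corollary~\ref{cor:Norms}, $\nm{\tau_\gamma^N}\to\infty$.
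\end{proof}

\begin{proposition}\label{prop:Gap}
We have $\eta>\lambda$.
\end{proposition}
\begin{proof}
Put $\Theta(w)=\log\nm w-\log|w|$, so that $\Theta\geq-C_2$ by~\eqref{eq:Homology}. It suffices to find one $n$ with $\Ex\,\Theta(w_n)>C_1$, because then Proposition~\ref{prop:Growth} gives
\[
n\eta\geq\Ex\log\nm{w_n}-C_1>\Ex\log|w_n|\geq n\lambda.
\]

Fix $m$ so that each inequality of Lemma~\ref{lem:Junction} fails with probability at most $1/8$. Write $e^{-C_3}$ for the factor $e^{-Cm}$ appearing there. Now let $z\in G$ act trivially on $H_1(F)$, and choose $b\geq1$ with $q=\Prob[w_b=z]>0$. Take $n=2m+kb$, and write $w_n=u_0z_1\cdots z_ku_1$, where $u_0$ and $u_1$ have $m$ letters and each $z_j$ has $b$ letters.

Let $w'$ be obtained from $w_n$ by choosing $J\in\{1,\dots,k\}$ uniformly and replacing $z_J$ by $z$. The law of the modified sequence of blocks has density $\#\{j\mid z_j=z\}/(qk)$ with respect to the original law. This density tends to $1$ in $L^1$ as $k\to\infty$. So for large $k$, the laws of $w'$ and $w_n$ are within $1/4$ in total variation.

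Given $J$, we have $w'=uzv$, where $u$ and $v$ are independent random words of length at least $m$. By Lemma~\ref{lem:Junction}, with probability at least $3/4$,
\[
\nm{uzv}\geq e^{-C_3}\nm{uz}\,\nm v\geq e^{-2C_3}\nm u\,\nm z\,\nm v.
\]
On the other hand, $|uzv|=|uv|\leq e^{2C_2}\nm u\,\nm v$. Hence $\Theta(w_n)\geq\log\nm z-2C_2-2C_3$ with probability at least $1/2$, and
\[
\Ex\,\Theta(w_n)\geq\tfrac12\bigl(\log\nm z-C_2-2C_3\bigr)-C_2.
\]
The constants $C_1$, $C_2$ and $C_3$ do not depend on $z$. By Lemma~\ref{lem:Separating}, we can choose $z$ so that the right side exceeds $C_1$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:Main} and~\ref{thm:Rate}]
Fix $\epsilon>0$. By~\eqref{eq:Homology} and~\eqref{eq:Lambda}, and since $\nm X\,\nm Y\geq1$, with probability at least $1-Ce^{-cn}$ we have
\[
\max\{1,|H_1(M_n)|\}\leq e^{(\lambda+\epsilon)n}\nm X\,\nm Y.
\]
Together with Propositions~\ref{prop:TwoSided} and~\ref{prop:Gap} and the Borel--Cantelli lemma, this proves Theorem~\ref{thm:Rate}. For Theorem~\ref{thm:Main}, take $\epsilon=(\eta-\lambda)/3$. Then with probability at least $1-Ce^{-cn}$,
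\[
\dim\HFa(M_n)\geq e^{(\eta-\epsilon)n}\nm X\,\nm Y\geq e^{\epsilon n}\max\{1,|H_1(M_n)|\},
\]
with constants independent of $X$ and $Y$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:Spheres}, \ref{cor:Plats} and~\ref{cor:Volume}]
The first is a special case of Theorem~\ref{thm:Main}. For the second, take $g=k-1$. The braid generators lift to the twists about the $\gamma_j$, which gives an admissible measure with $G=\Hyp$, and $\Sigma(L_n)=M(T,w_nT)$ up to orientation. Apply Theorems~\ref{thm:OS} and~\ref{thm:Main}. For the third, Viaggi~\cite{Viaggi} proved that under these hypotheses $\vol(M_n)/n$ converges almost surely to a positive constant. Combine this with Theorem~\ref{thm:Rate}.
\end{proof}

\subsection{An example}
The hypothesis $g\geq2$ is necessary, since every rational homology sphere of Heegaard genus one is an L-space. The only step of the argument which really depends on it is Lemma~\ref{lem:Separating}.

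It is also necessary that $\supp\mu$ generate $G$ as a semigroup, and not merely as a group. Let $\mu$ be uniform on the elements $\tau_{\gamma_j}$ with $j$ even and $\tau_{\gamma_j}^{-1}$ with $j$ odd. These generate $\Hyp$ as a group. Every word in them gives an alternating plat diagram, which is connected once each even generator has appeared. The branched double cover of such a link is an L-space~\cite{OS05}. So for this measure, $M(T,w_nT)$ is an L-space with probability tending to one. If we add the inverses of the generators to $\supp\mu$, with any positive weights however small, then Theorem~\ref{thm:Main} applies and the probability tends to zero exponentially fast.

\end{document}
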